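# Products of Kochergin flows are Kakutani rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify products of two or more Kochergin flows up to Kakutani equivalence, for arbitrary exponents and all rotation numbers of Roth type. Every Kakutani equivalence between two such products is cohomologous to a product of affine isomorphisms, up to a constant rescaling of time. In particular, no such product is standard. We also give Diophantine rotation numbers for which the product of two Kochergin flows is standard.

## 1 Introduction

Two ergodic flows are Kakutani equivalent if one is isomorphic to an integrable time change of the other. A flow is *standard* (loosely Kronecker) if it is equivalent to an ergodic linear flow on $\mathbb T^2$. Non-standard systems of zero entropy were constructed in [F], [K], [ORW]. Ratner proved that the horocycle flow is standard [R1] while its Cartesian square is not [R2], and introduced a numerical invariant [R3]. Kanigowski, Vinhage and Wei [KVW] studied this invariant for general unipotent flows. Lindenstrauss and Wei [LW] then showed that Kakutani equivalences between non-standard unipotent flows on semisimple quotients come from isomorphisms.

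We prove such a rigidity theorem outside homogeneous dynamics. A *Kochergin flow* [Ko] is a special flow over an irrational rotation whose roof has one singularity of type $|x|^{-\gamma}$, $0<\gamma<1$. These flows model smooth flows on $\mathbb T^2$ with a degenerate fixed point, and each of them is standard.

Kanigowski and Wei [KW] proved that a product of two Kochergin flows is not standard, provided that the exponents differ and the denominators of both rotation numbers satisfy $q_{n+1}<Cq_n\log q_n(\log n)^2$. Under the same assumptions, Wei [W] bounded Ratner's invariant and obtained countably many inequivalent non-smooth products. Remarks 2.4 and 2.5 of [KW] suggest three extensions: equal exponents, uncountably many inequivalent smooth products, and rotation numbers in
$$\mathscr D_\xi=\{\alpha\notin\mathbb Q:\ q_{n+1}\le C(\alpha)q_n^{1+\xi}\text{ for all }n\}$$
for small $\xi>0$. All three follow from the theorem below. The numbers of Roth type form the full measure set $\bigcap_{\xi>0}\mathscr D_\xi$, which contains the set used in [KW].

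**Theorem 1.1.** *Let $k,l\ge2$ and $\gamma_1,\dots,\gamma_k,\gamma'_1,\dots,\gamma'_l\in(0,1)$. There is $\xi>0$, depending only on these exponents, with the following property. Let $T=T^1\times\dots\times T^k$ and $S=S^1\times\dots\times S^l$ be products of Kochergin flows with these exponents and with rotation numbers $\alpha_i,\beta_j\in\mathscr D_\xi$.*

*(i) Neither $T$ nor $S$ is standard.*

*(ii) Let $\Phi$ be a Kakutani equivalence from $T$ to $S$, with mean speed $\bar\omega$. Then $k=l$ and, after renumbering, $\gamma_i=\gamma_i'$ and*
$$S_{\chi(z)}\Phi(z)=(\psi_1(z_1),\dots,\psi_k(z_k))\quad\text{a.e.},$$
*where $\chi$ is measurable and $\psi_i$ is an isomorphism from $(T^i_t)$ to $(S^i_{\bar\omega t})$.*

*(iii) Each $\psi_i$ is affine in the sense of Section 2.2. In particular, $\alpha_i$ and $\beta_i$ lie in one $GL_2(\mathbb Z)$-orbit.*

Thus $T$ and $S$ are Kakutani equivalent exactly when their factors can be paired so that the cohomological equation (2.1) is solvable for each pair, with a common $\bar\omega$.

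**Corollary 1.2.** *Let $(T_t)$ be a Kochergin flow whose rotation number is of Roth type and not quadratic. Then the flows $(T_t\times T_{ct})_{t\in\mathbb R}$, $c\ge1$, are pairwise Kakutani inequivalent.*

If $T$ is smooth, this is a continuum of inequivalent smooth flows on $\mathbb T^4$. Compare the examples of Benhenda [B], obtained by approximation by conjugation.

One might expect Theorem 1.1 to hold for all Diophantine numbers. Already part (i) fails, even for different exponents.

**Theorem 1.3.** *Let $f_1,f_2$ be Kochergin roofs with exponents at most $\Gamma<1$ and with $\int f_1/\int f_2\in\mathscr D_1$. Suppose that the denominators of $\alpha$ satisfy $q_{n+1}\ge q_n^{250/(1-\Gamma)}$ infinitely often. Then the product of the special flows over $\alpha$ under $f_1$ and $f_2$ is standard.*

Other smooth systems with standard products were constructed in [GK] and [T]. We do not determine the best value of $\xi$ in Theorem 1.1.

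The proof of Proposition 3.1 uses the dyadic decomposition and the two time windows of [KW], which build on [R2]. A determinant estimate replaces their assumption $\gamma_1\ne\gamma_2$. As in [LW], we apply this matching statement to transformations that preserve the orbit structure. The rest of the argument in [LW] uses renormalization, which is unavailable here. Instead we show that the equivalence is differentiable transversally to the orbits, in an anisotropic sense reminiscent of Pansu's [P].

**Plan of the paper.** Section 2 contains definitions and three lemmas on ergodic sums. Section 3 derives Theorem 1.1 from three propositions, which are proved in Sections 4–6. Section 7 proves Theorem 1.3. The lemmas of Section 2 are proved in the Appendix.

## 2 Basic definitions

### 2.1 Kakutani equivalence

A *Kakutani equivalence* from $(X,\mu,T_t)$ to $(Y,\nu,S_t)$ is a bimeasurable bijection $\Phi$ between invariant conull sets such that
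$$\Phi(T_tz)=S_{\tau(z,t)}\Phi(z),\qquad \tau(z,t)=\int_0^t\omega(T_sz)\,ds,\qquad \nu=\Phi_*(\omega\mu/\bar\omega).$$
Here $\omega>0$ is integrable and $\bar\omega=\int\omega\,d\mu$ is the *mean speed*. Maps of the form $z\mapsto S_{\chi(z)}\Phi(z)$ are *cohomologous* to $\Phi$. We use two known facts.

**(F1)** If $\bar\omega=1$, then $\Phi$ is cohomologous to a Kakutani equivalence with $\bar\omega=1$ and $\frac12\le\omega\le2$. See [K, Proposition 2.3] and [ORW, Theorem 1.4], or [LW, Lemma 3.3].

Call $z,z'$ *$(\epsilon,\mathcal P,R)$-matchable* if there is an increasing absolutely continuous bijection $h$ between two subsets of $[0,R]$ of measure greater than $(1-\epsilon)R$, with $|h'-1|<\epsilon$, such that $T_tz$ and $T_{h(t)}z'$ always lie in the same atom of $\mathcal P$.

**(F2)** Let an ergodic flow of zero entropy have an increasing generating sequence of finite partitions. Suppose that for each $\mathcal P$ in the sequence and each $\epsilon>0$, there are arbitrarily large $R$ for which the $(\epsilon,\mathcal P,R)$-matchable pairs have measure greater than $1-\epsilon$. Then Ratner's invariant vanishes in every scale, so the flow is standard. See [R3] and [KVW, Section 2].

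### 2.2 Special flows

Let $f^{(n)}$, $n\in\mathbb Z$, be the ergodic sums of $f$ over the rotation by $\alpha$, and let $\bar f=\int f$. The special flow acts on $\{(x,r):0\le r<f(x)\}$, with normalized area, by
$$T_tz=(x+N\alpha,\ r+t-f^{(N)}(x)),\qquad z=(x,r),$$
where $N=N(z,t)$ is the integer for which this point lies under the roof.

Put $\Lambda=\mathbb Z+\mathbb Z\alpha$ and $F(x,p+n\alpha)=f^{(n)}(x)$. The phase space is also the quotient of $\mathbb R^2$ by the relations $(x,s)\sim(x+\lambda,s-F(x,\lambda))$, $\lambda\in\Lambda$. Define $\Lambda'$ and $G$ likewise for a flow $S$ over $\beta$ under $g$.

An isomorphism from $(T_t)$ to $(S_{\bar\omega t})$ is *affine* if it is induced by
$$(x,s)\mapsto(Mx+y_0,\ \bar\omega s+u(x)),\qquad M\Lambda=\Lambda',$$
with $u:\mathbb R\to\mathbb R$ measurable. Such a map induces an isomorphism exactly when
$$\bar\omega F(x,\lambda)-G(Mx+y_0,M\lambda)=u(x+\lambda)-u(x)\quad\text{a.e., for all }\lambda\in\Lambda.\tag{2.1}$$

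### 2.3 Flows under consideration

A *Kochergin roof* of exponent $\gamma\in(0,1)$ is a positive function $f\in C^2(\mathbb T\setminus\{0\})$ such that $f(x)\sim A_\pm|x|^{-\gamma}$ as $x\to0^\pm$, with $A_\pm>0$, and such that $f',f''$ satisfy the differentiated asymptotics. This is the class of [KW], with the sign of $\gamma$ reversed. We do not normalize $\bar f$, so the class is closed under rescaling of time. The flows are mixing [Ko], so their products are ergodic.

### 2.4 Notation

Let $T^i$ have roof $f_i$ and let $S^j$ have roof $g_j$. The products act on $(X,\mu)$ and $(Y,\nu)$. We write $z=(x,r)\in X$ and $\pi z=x\in\mathbb T^k$, and similarly on $Y$. Points of $\mathbb T$ are represented in $(-\frac12,\frac12]$, and $\|\cdot\|$ is the distance to $\mathbb Z$.

For $\mathbf s\in\mathbb R^k$ put $T_{\mathbf s}=\prod_i T^i_{s_i}$. This is a free $\mathbb R^k$-action, and $T_t=T_{t\mathbf 1}$. Vectors are multiplied coordinatewise. Put
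$$F^{(n)}(x)=(f_i^{(n_i)}(x_i))_i,\qquad N(z,t)=(N(z_i,t))_i,\qquad a_i(z,t)=f_i'^{(N(z_i,t))}(x_i).$$
Define $G^{(m)}(y)$, $N(w,t)$ and $b_j(w,t)$ in the same way on $Y$. We also put
$$\rho(v)=\max_i|v_i|^{1/(1+\gamma_i)},\qquad |v|_L=\max_iL^{1+\gamma_i}|v_i|,\qquad \operatorname{osc}v=\max_{i,j}|v_i-v_j|,$$
using the exponents $\gamma'_j$ on the side of $Y$. The symbol $\equiv$ means equality modulo $\mathbb R\mathbf 1$.

Fix $\theta>0$ such that $1000\theta$ is smaller than every exponent, its distance to $1$, and every nonzero difference of two exponents. Set
$$\zeta=\theta^2,\qquad \eta=\theta^4,\qquad \xi=\eta/3.$$
Every $\alpha\in\mathscr D_\xi$ satisfies
$$\|n\alpha\|\ge c|n|^{-1-\xi}\qquad(n\ne0).\tag{2.2}$$
Outside Section 7, the scales $L,R$ are powers of $2$.

A statement holds *on large sets* if, for every $\epsilon>0$, there is a compact $K\subset X$ with $\mu(K)>1-\epsilon$ such that it holds for points in $K$ and base points in $\pi K$. Constants, and the meaning of "$L$ large", may depend on $K$. By the theorems of Lusin and Egorov, we may assume that finitely many given measurable functions are continuous on $K$ and that given a.e. limits are uniform on $K$.

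We use the strong density theorem [JMZ]: a measurable set has density one at almost all of its points with respect to boxes parallel to the axes.

### 2.5 Denjoy–Koksma estimates

**Lemma 2.1.** *Let $\alpha\in\mathscr D_\xi$. For a.e. $x$ there is $C=C(x)$ such that, for $|n|\le L$ and $|v|\le C^{-1}L^{-1-\eta}$, we have $x+v+n\alpha\ne0$ and*
$$|f^{(n)}(x)-n\bar f|\le CL^{\gamma+\eta},\qquad |f'^{(n)}(x+v)|\le CL^{1+\gamma+\eta},\qquad |f''^{(n)}(x+v)|\le CL^{2+\gamma+\eta}.$$
*Moreover, for large $n$, $f''^{(n)}\ge cn^{2+\gamma-\eta}$ wherever it is defined.*

**Lemma 2.2.** *For a Kochergin flow and $0<\lambda<1$,*
$$\operatorname{Leb}\Big\{x:\sum_{|j|\le n}|f'(x+j\alpha)|>(n/\lambda)^{1+\gamma}\Big\}\le C\lambda,$$
$$\limsup_{t\to\infty}\mu\Big\{z:\sup_{0\le s\le t}|a(z,s)|>(t/\lambda)^{1+\gamma}\Big\}\le C\lambda.$$

Call a pair of times $(t,t')$ *$L$-regular for $w\in Y$* if
$$|e|_L\le L^{4\zeta}\max\big(\operatorname{osc}(b(w,t)e),\ \operatorname{osc}(b(w,t')e)\big)\quad\text{for all }e\in\mathbb R^l.$$
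This says that the shears in different factors cannot cancel at both times.

**Lemma 2.3.** *The following hold for a.e. $w\in Y$, and likewise on $X$.*

*(a) The proportion of $t\in[0,L]$ with $|b_j(w,t)|<L^{1+\gamma_j'-\zeta/2}$ for some $j$ tends to $0$ as $L\to\infty$.*

*(b) For large $L$, all but a proportion $L^{-\eta}$ of the pairs in $[0,L^{1-\zeta}]\times[0,L]$ are $L$-regular for $w$.*

## 3 Proof of Theorem 1.1

After rescaling time and applying (F1), we assume that $\bar\omega=1$ and $\frac12\le\omega\le2$.

### 3.1 Matchings and non-standardness

**Proposition 3.1.** *There are $Y_0\subset Y$ with $\nu(Y_0)>0.99$ and constants $\rho_0,L_*>0$ with the following property. Let $w,w'\in Y$ and let $h$ be $4$-Lipschitz with $h(0)=0$. Put*
$$e(t)=\pi S_{h(t)}w'-\pi S_tw,\qquad \mathcal G=\{t\ge0:\ S_tw,\,S_{h(t)}w'\in Y_0,\ \rho(e(t))\le\rho_0\}.$$
*Suppose that $L_*\le L_0\le L_1\le\infty$ and that $|\mathcal G\cap[0,L]|\ge L/2$ for all finite $L\in[L_0,L_1]$. Then $\rho(e(t_0))\le L_1^{-1+5\zeta}$ for some $t_0$. If $\rho(e(0))\le1/L_0$, one can take $t_0=0$.*

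The proof is in Section 6. In the next lemma $T$ may be any ergodic flow.

**Lemma 3.2.** *Let $(U_{\mathbf s})$ be a measure preserving $\mathbb R^d$-action commuting with $T$. There is a linear map $\kappa:\mathbb R^d\to\mathbb R^l/\mathbb R\mathbf 1$ such that, for every $\mathbf s$ and a.e. $z$,*
$$\Phi(U_{\mathbf s}z)=S_{\sigma(z,\mathbf s)}\Phi(z)\quad\text{with}\quad\sigma(z,\mathbf s)\in\mathbb R^l,\quad\sigma(z,\mathbf s)\equiv\kappa\mathbf s.$$

*Proof.* Let $\mathbf s$ be small. Outside a set of $\mu$-measure $0.05$, the points $w=\Phi z$ and $w'=\Phi U_{\mathbf s}z$ lie in $Y_0$ and satisfy $\rho(\pi w'-\pi w)\le\rho_0$. Define $h$ by $h(\tau(z,t))=\tau(U_{\mathbf s}z,t)$. By the ergodic theorem, Proposition 3.1 applies with $L_1=\infty$ for a.e. $z$. So $w$ and $w'$ lie on one $\mathbb R^l$-orbit. By composition, this holds for every $\mathbf s$.

Commutation and freeness give
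$$\sigma(T_tz,\mathbf s)+\tau(z,t)\mathbf 1=\sigma(z,\mathbf s)+\tau(U_{\mathbf s}z,t)\mathbf 1.$$
Hence the class of $\sigma(z,\mathbf s)$ modulo $\mathbb R\mathbf 1$ is $T$-invariant, and so a.e. constant. It is measurable and additive in $\mathbf s$, hence linear. ∎

*Proof of Theorem 1.1(i).* Suppose that $\Phi$ maps a linear flow on $\mathbb T^2$ to $S$. Apply Lemma 3.2 to the action of $\mathbb R^2$ by translations. Then $\kappa$ vanishes on $\mathbb Z^2$, so $\kappa=0$. Thus every translation preserves almost every orbit of the linear flow, which is absurd. The same argument applies to $T$. ∎

### 3.2 The base map

Apply Lemma 3.2 to $(T_{\mathbf s})$, and apply it to $\Phi^{-1}$ and $(S_{\mathbf s})$. The two resulting maps induce mutually inverse isomorphisms between $\mathbb R^k/\mathbb R\mathbf 1$ and $\mathbb R^l/\mathbb R\mathbf 1$. Hence $k=l$.

Consider the conull set of $z$ for which the conclusion of Lemma 3.2 holds for a.e. $\mathbf s$. The conclusion then holds for any two points $z,T_{\mathbf s}z$ of this set, as one sees by comparing both with a generic third point of the orbit. By Fubini's theorem, choose a small height vector $r^0$ such that $(x,r^0)$ lies in this set for a.e. $x$.

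Write $\Phi(x,r^0)=(\varphi(x),u(x))$. Then there is a cocycle $m(x,n)\in\mathbb Z^k$, $n\in\mathbb Z^k$, with
$$\varphi(x+n\alpha)=\varphi(x)+m(x,n)\beta,\tag{3.1}$$
$$G^{(m(x,n))}(\varphi(x))+u(x+n\alpha)-u(x)\equiv\kappa F^{(n)}(x).\tag{3.2}$$

For $z=(x,r)$ we have $\pi\Phi(z)=\varphi(x)+\iota(z)\beta$, with $\iota$ measurable and $\mathbb Z^k$-valued. So for $t\ge0$ and $n=N(z,t)$,
$$m:=m(x,n)=\iota(z)+N(\Phi z,\tau(z,t))-\iota(T_tz).$$
On large sets, that is for $z,T_tz\in K$, this and Lemma 2.1 give, for every $j$,
$$|m_j|\le C(1+t),\qquad t\le C(1+|m_j|),\qquad g_j'^{(m_j)}(\varphi_j(x))=b_j(\Phi z,\tau(z,t))+O(1).\tag{3.3}$$

**Proposition 3.3.** *After renumbering the $S^j$, we have $\gamma_i'=\gamma_i$, and $\kappa$ is multiplication by a nonzero scalar. There are $M_1,\dots,M_k\neq0$ such that the following hold on large sets.*

*(A) If $\gamma_j\le\gamma_i$ for all $j$ with $v_j\ne0$, then*
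$$|\varphi_i(x+v)-\varphi_i(x)-M_iv_i|\le C|v|^{1+\theta/3}.$$

*(B) If $n=N(z,t)$ with $t\ge0$, then*
$$|M_i\,g_i'^{(m_i(x,n))}(\varphi_i(x))-\kappa f_i'^{(n_i)}(x_i)|\le C(1+t)^{1+\gamma_i-\theta/2}.$$

Now renumber both products so that $\gamma_1$ is the largest exponent.

**Proposition 3.4.** *There is a measurable $\varphi_*:\mathbb T\to\mathbb T$ such that $\varphi_1(x)\in\varphi_*(x_1)+\mathbb Z\beta_1$ a.e.*

These propositions are proved in Sections 5 and 4 respectively. We first finish the proof of the theorem.

### 3.3 Proof of (ii)

By Proposition 3.4, there is a map $\Phi'$ cohomologous to $\Phi$ whose first component is $(\varphi_*(x_1),0)$. We have
$$\Phi'(T_{\mathbf s}z)=S_{\kappa\mathbf s+\vartheta\mathbf 1}\Phi'(z)$$
for a real number $\vartheta$. The first component shows that $\vartheta=\vartheta(z_1,s_1)$ and that $\vartheta(z_1,0)=0$. By ergodicity of the remaining factors, $\Phi_2'(z)=\Psi_{z_1}(z_2)$ depends only on $(z_1,z_2)$.

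For a.e. $z_1$, the map $\Psi_{z_1}$ intertwines $T^2_s$ with $S^2_{\kappa s}$. It is measure preserving, because its image measure is invariant and is carried by generic points of $S^2$. Let $\mathcal H$ be the set of all measure preserving maps that intertwine these two flows, with the separable topology of convergence in measure. The flow $S^2$ acts on $\mathcal H$ by composition.

Its orbits are open. Indeed, let $\Psi,\Psi'\in\mathcal H$ be close. Take $w,w'\in Y$ with second components $\Psi z_2,\Psi'z_2$ and with the same generic remaining components. By the ergodic theorem, Proposition 3.1 applies with $h(t)=t$ and $L_1=\infty$. So $\Psi'z_2=S^2_s\Psi z_2$ for some $s=s(z_2)$, and $s$ is constant by ergodicity.

Hence $\mathcal H$ has countably many orbits. Since $\Psi_{T^1_sz_1}=S^2_{\vartheta(z_1,s)}\Psi_{z_1}$, ergodicity of $T^1$ gives a single $\Psi$ and a measurable $\chi'$ with $\Psi_{z_1}=S^2_{\chi'(z_1)}\Psi$. Then $\vartheta(z_1,s)=\chi'(T^1_sz_1)-\chi'(z_1)$.

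So $\Phi''(z)=S_{-\chi'(z_1)}\Phi'(z)$ satisfies $\Phi''T_{\mathbf s}=S_{\kappa\mathbf s}\Phi''$. Its $i$-th component is invariant under all $T^j$ with $j\ne i$, so $\Phi''=\psi_1\times\dots\times\psi_k$.

The cocycle $\tau(z,t)$ is cohomologous to $\kappa t$, so $\kappa=\bar\omega=1$. The map $\Phi''$ is measure preserving, again by genericity. It is a.e. injective, because it is equivariant and, like $\Phi$, sends distinct $T$-orbits to distinct $S$-orbits. Thus each $\psi_i$ is an isomorphism. ∎

### 3.4 Proof of (iii)

Fix $i$ and drop it from the notation. Lift the base map of $\psi$ to a periodic function $\varphi:\mathbb R\to\mathbb R$. Let $\operatorname{ht}(p+n\alpha)=|n|$ be the *height* in $\Lambda$, and similarly in $\Lambda'$.

Apply Proposition 3.3(A) to $\Phi''$. We obtain $M\neq0$ and periodic sets $E\subset\mathbb R$, of density arbitrarily close to $1$, on which $d(x)=\varphi(x)-Mx$ satisfies
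$$|d(x')-d(x)|\le C|x'-x|^{1+\theta/3}\qquad(|x'-x|\le1).\tag{3.4}$$
Since $\psi$ is an isomorphism, $g^{(m(x,n))}(\varphi(x))=f^{(n)}(x)+O(1)$ on $E$. So for $\lambda\in\Lambda$ and $x,x+\lambda\in E$, the element $\varphi(x+\lambda)-\varphi(x)$ of $\Lambda'$ has height at most $C(1+\operatorname{ht}\lambda)$.

*First, $M\Lambda\subset\Lambda'$.* Let $\lambda_n=q_n\alpha-p_n$, so that $\lambda_{n+1}=\mathfrak a_{n+1}\lambda_n+\lambda_{n-1}$ with $\mathfrak a_n$ the partial quotients. Put $\lambda_n'=\varphi(x+\lambda_n)-\varphi(x)$ for some $x\in E\cap(E-\lambda_n)$.

By (3.4), the element $\lambda'_{n+1}-\mathfrak a_{n+1}\lambda'_n-\lambda'_{n-1}$ has size $O(q_n^{-1-\theta/3})$. Its height is $O(q_n^{1+\eta})$, so by (2.2) it vanishes for large $n$. Thus $\lambda_n'-M\lambda_n$ eventually satisfies the same recurrence as $q_n$ and $\lambda_n$, and is a linear combination of them. Being $o(\lambda_n)$, it is zero. Since $\lambda_n,\lambda_{n+1}$ generate $\Lambda$, the claim follows.

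*Next, $d$ is essentially countably valued.* Let $x,x'\in E\cap[0,1]$ belong to a set of uniform density points of $E$. Suppose that $|d(x)-d(x')|=\delta^{1+\theta/6}$ with $\delta>0$ small.

Choose $\lambda\in\Lambda$ with $|x+\lambda-x'|\le\delta$ and $\operatorname{ht}\lambda\le C\delta^{-1-\eta}$. By density, there is $\tilde x\in E\cap(E-\lambda)$ with $|\tilde x-x|\le\delta$. Then $d(\tilde x+\lambda)-d(\tilde x)$ lies in $\Lambda'$ and has height $O(\delta^{-1-\eta})$. By (3.4), its size is $(1+o(1))\delta^{1+\theta/6}$. This contradicts (2.2), so $d$ takes a discrete set of values on such points.

The class of $d$ modulo $\Lambda'$ is $\Lambda$-invariant. By ergodicity, $\varphi(x)\in Mx+y_0+\Lambda'$ a.e. for some $y_0$. The same argument for $\psi^{-1}$ gives $M'$ with $M'\Lambda'\subset\Lambda$, and composing the two maps gives $M'M=1$. So $M\Lambda=\Lambda'$ and $\psi$ is affine. ∎

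*Proof of Corollary 1.2.* If $\alpha$ is not quadratic, then $M\Lambda=\Lambda$ forces $M=\pm1$. An affine isomorphism from $(T_t)$ to $(T_{\bar\omega t})$ multiplies area by $|M|\bar\omega$ and maps a fundamental domain onto a fundamental domain. Hence $\bar\omega=1$. By Theorem 1.1, the products with parameters $c,c'$ can therefore be equivalent only if $c'=c^{\pm1}$. ∎

## 4 Proof of Proposition 3.4

So far we control $m(x,n)$ only when $n$ comes from the diagonal flow. The next lemma reaches other vectors $p$ by two pieces of diagonal orbits and small horizontal moves. It holds for any numbering of the factors and is proved in Section 6.

**Lemma 4.1.** *Let $K_0\subset X$ be a compact set, of measure close enough to $1$, over which the roofs and the constants of Lemma 2.1 are bounded. There is $E\subset\pi K_0$, whose measure tends to $1$ as $\mu(K_0)\to1$, such that the following holds for large $L$. Suppose that $x,x+p\alpha\in E$, that $|p|\le L^{1-\zeta}$, and that*
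$$L^{-1-\gamma_i+\zeta}\big(1+|f_i^{(p_i)}(x_i)-f_1^{(p_1)}(x_1)|\big)\le\delta_i\le L^{-1-\zeta}\qquad(2\le i\le k).\tag{4.1}$$
*Let $V=\{v:v_1=0,\ |v_i|\le\delta_i\}$. Then there are $v,v'\in V$, points $z,z'\in K_0$ over $x+v$ and $x+p\alpha+v'$, and times $t,t'\in[0,L]$, such that*
$$T_tz,\ T_{t'}z'\in K_0\qquad\text{and}\qquad n:=N(z,t)=p+N(z',t').$$

**Lemma 4.2.** *Fix $j$, and let $\delta_i=L^{-d_i}$ with $1+\zeta\le d_i\le1+\gamma_i-\zeta$. Suppose that, on large sets,*
$$|\varphi_j(x+v)-\varphi_j(x)|\le CL^{-1-\theta/3}\quad\text{for all }L\text{ and }v\in2V.$$
*Then, on large sets and in the situation of Lemma 4.1,*
$$m_j(x,p)=m_j(x+v,n)-m_j(x+p\alpha+v',n-p),\qquad\text{and so}\qquad|m_j(x,p)|\le CL.$$

*Proof.* Call the difference on the right $m_L$. By (3.3), $|m_L|\le CL$. Apply the hypothesis to the three pairs
$$(x,\ x+v),\qquad(x+p\alpha,\ x+p\alpha+v'),\qquad(x+v+n\alpha,\ x+v'+n\alpha).$$
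With (3.1), this gives $\|(m_j(x,p)-m_L)\beta_j\|\le CL^{-1-\theta/3}$.

The assumptions on $x,p$ remain true at every larger scale. By (2.2), $m_L=m_{2L}=m_{4L}=\cdots$. Letting the scale tend to infinity gives $m_L=m_j(x,p)$. ∎

**Sketch of the proof of Proposition 3.4.** Move $x$ without changing $x_1$. By (B), the sums of $g_1'$ along the two image orbits nearly agree. But $g_1$ is convex near its singularity, so these sums separate unless the displacement of $\varphi_1$ is zero.

*Proof of Proposition 3.4.* Write $\gamma=\gamma_1$ and
$$\Delta(x,n)=M_1g_1'^{(m_1(x,n))}(\varphi_1(x))-\kappa f_1'^{(n_1)}(x_1).$$
By (A), Lemma 4.2 applies with $j=1$ and $d_i=1+\zeta$. We claim that, on large sets, the conditions
$$|p|\le L^{1-\zeta},\qquad 1+|f_i^{(p_i)}(x_i)-f_1^{(p_1)}(x_1)|\le L^{\gamma_i-2\zeta}\quad(i\ge2)\tag{4.2}$$
imply
$$|m_1(x,p)|\le CL,\qquad|\Delta(x,p)|\le CL^{1+\gamma-\theta/4}.\tag{4.3}$$

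The first bound is Lemma 4.2. For the second, use the formula for $m_1(x,p)$ in that lemma, the cocycle identity, and $v_1=v_1'=0$. They show that $\Delta(x,p)$ equals
$$\Delta(x+v,n)-\Delta(x+p\alpha+v',n-p),$$
except that two sums of $g_1'$, of length $O(L)$, are evaluated at points moved by $O(L^{-1-\theta/3})$. By Lemma 2.1, this changes them by $O(L^{1+\gamma+\eta-\theta/3})$. Now (B) gives (4.3).

Fix a large set $K$. For small $v$ with $v_1=0$, put $e(x)=\varphi_1(x+v)-\varphi_1(x)$ and
$$A_R=\{z=(x,r)\in K:\ x+v\in\pi K,\ R^{-1-\theta/10}<|e(x)|\le(R/2)^{-1-\theta/10}\}.$$
The constants below do not depend on $v$.

Suppose that $z,T_tz\in A_R$, where $R$ is large and $0\le t\le R$. Let $n=N(z,t)$. By Lemma 2.1,
$$|f_i^{(n_i)}(x_i+v_i)-f_1^{(n_1)}(x_1)|\le CR^{\gamma_i+\eta}.$$
So $(x+v,n)$ satisfies (4.2) with $L\asymp R^{1+\theta/50}$, and therefore
$$|m_1(x+v,n)|\le CR^{1+\theta/50},\qquad|\Delta(x+v,n)|\le CR^{1+\gamma-\theta/5}.$$
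By (3.3) and (B), the same bounds hold with $x$ in place of $x+v$.

We also have
$$(m_1(x+v,n)-m_1(x,n))\beta_1=e(x+n\alpha)-e(x)=O(R^{-1-\theta/10})\quad\text{in }\mathbb T.$$
By (2.2), the two integers have a common value $m$. If $m$ is large, then with $y=\varphi_1(x)$ Lemma 2.1 gives
$$cR^{-1-\theta/10}m^{2+\gamma-\eta}\le|g_1'^{(m)}(y+e(x))-g_1'^{(m)}(y)|=\frac{|\Delta(x+v,n)-\Delta(x,n)|}{|M_1|}\le CR^{1+\gamma-\theta/5}.$$
In all cases $|m|\le CR^{1-\theta/40}$, and so $t\le CR^{1-\theta/40}$ by (3.3).

Thus every orbit segment of length $R$ spends time at most $CR^{1-\theta/40}$ in $A_R$. Hence $\mu(A_R)\le CR^{-\theta/40}$. By (A), $A_R$ is empty below a threshold that tends to infinity as $v\to0$. Summing over $R$ and then enlarging $K$, we obtain
$$\operatorname{Leb}\{x:\varphi_1(x+v)\ne\varphi_1(x)\}\to0\qquad(v\to0,\ v_1=0).$$

Average this over $v$ in a small ball. It follows that for a.e. $x_1$ the distribution of $\varphi_1(x_1,\cdot)$ has an atom: otherwise the inequality would hold for a.e. $v$ and a.e. $x$ in that fibre. By (3.1) and ergodicity of the $\mathbb Z^{k-1}$-action on the fibre, $\varphi_1(x_1,\cdot)$ lies a.e. in a single orbit of $\beta_1$. Take $\varphi_*(x_1)=\varphi_1(x_1,x^*)$ for a generic fixed $x^*$. ∎

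## 5 Proof of Proposition 3.3

**Sketch of the proof.** Proposition 3.1 gives Hölder continuity of $\varphi$. By (3.2), the shear between two nearby orbits is carried to the shear between their images. Reading this at two times determines the increments of $\varphi$ as a linear function, with a small error. The derivative is constant by ergodicity, and the heavy tails of the shears force it to be a weighted permutation.

### 5.1 Hölder continuity

We show that, on large sets,
$$\rho(\varphi(x')-\varphi(x))\le C\rho(x'-x)^{1-6\zeta}.\tag{5.1}$$

Choose a compact $K_1\subset\Phi^{-1}Y_0$ with $\mu(K_1)>0.97$, away from the floors and roofs, on which $\pi\Phi$ is continuous. Fix a generic small height vector $r$. There are compact sets $E\subset\mathbb T^k$, of measure arbitrarily close to $1$, such that:

- $\varphi$ and $\iota(\cdot,r)$ are continuous on $E$, and Lemma 2.1 is uniform on $E$;
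- for $x\in E$ and all $L$ beyond some $L_0\ge L_*$, the orbit of $(x,r)$ spends at least $96\%$ of $[0,L]$ in $K_1$.

Let $x,x'\in E$ be close, and let $L_1$ be maximal with $\rho(x'-x)\le L_1^{-1-2\eta}$. For $|n|\le CL_1$, Lemma 2.1 gives $F^{(n)}(x')-F^{(n)}(x)=O(L_1^{-\eta})$. So for $0\le t\le2L_1$, the points $T_t(x,r)$ and $T_t(x',r)$ are close whenever both lie in $K_1$.

Take $w=\Phi(x,r)$ and $w'=\Phi(x',r)$, and define $h$ by $h(\tau((x,r),t))=\tau((x',r),t)$. For $L_0\le L\le L_1$ we get $|[0,L]\setminus\mathcal G|\le0.32L$. By continuity, $e(0)=\varphi(x')-\varphi(x)$ and $\rho(e(0))\le1/L_0$. Proposition 3.1 gives (5.1).

### 5.2 Preservation of the shear

Let $Q_L=\{v:|v|_L\le L^\theta\}$. Suppose that $L$ is large, $z,T_tz\in K$, $0\le t\le2L$, $n=N(z,t)$ and $v\in Q_L$. Suppose also that $x+v$ and $x+v+n\alpha$ lie in $\pi K$. Put $e=\varphi(x+v)-\varphi(x)$. We claim that, on large sets,
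$$\operatorname{osc}\big(b(\Phi z,\tau(z,t))\,e-\kappa(a(z,t)\,v)\big)\le C.\tag{5.2}$$

By (5.1), $|e|_L\le L^{3\theta}$, and the same bound holds for the increment of $\varphi$ at $x+n\alpha$. By Lemma 2.1, $\operatorname{osc}F^{(n)}(x+v)\le CL^{\theta+\eta}$.

Again by (5.1), Lemma 4.2 applies for every $j$ with $d_i=1+\gamma_i-3\theta$. Use it for $(x+v,n)$, at a scale comparable to $L^{1+\theta}$. It gives $|m(x+v,n)|\le CL^{1+\theta}$. By (3.1),
$$\|(m_j(x+v,n)-m_j(x,n))\beta_j\|\le2L^{-1-\gamma_j'+3\theta}.$$
So $m(x+v,n)=m(x,n)$, by (2.2) and (3.3).

Now subtract (3.2) at $x$ from (3.2) at $x+v$ and expand to first order. By Lemma 2.1, the remainders are $O(v_i^2L^{2+\gamma_i+\eta})$ and $O(e_j^2L^{2+\gamma_j'+\eta})$, and both are bounded. With (3.3), this proves (5.2).

Restrict $z$ and $T_tz$ to a large subset $K'\subset K$ lying over uniform density points of $\pi K$. Then (5.2) holds for *most* $v\in Q_L$, meaning a proportion $1-o(1)$ as $L\to\infty$. We will use the following remark. A linear map bounded by $A$ on most of $Q_L$ is bounded by $2A$ on $Q_L$, since every point of $Q_L$ is a difference of two good points.

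### 5.3 The derivative

Fix a generic $z\in K'$. For large $L$, Lemma 2.3(b) and the ergodic theorem give an $L$-regular pair $(\tau(z,t),\tau(z,t'))$ for $\Phi z$, with $T_tz,T_{t'}z\in K'$ and $0\le t,t'\le2L$.

By regularity, the linear system in $e$ formed by (5.2) at these two times has a left inverse of norm $O(L^{4\zeta})$. So there is a matrix $D_L$ such that
$$|\varphi(x+v)-\varphi(x)-D_Lv|_L\le CL^{4\zeta}\quad\text{for most }v\in Q_L.$$
The box $Q_{2L}$ is a fixed proportion of $Q_L$. Comparing the two scales, and then using (5.1), we get
$$|(D_L-D_{2L})_{ji}|\le CL^{\gamma_i-\gamma_j'-\theta+4\zeta},\qquad|(D_L)_{ji}|\le CL^{\gamma_i-\gamma_j'+2\theta}.$$

If $\gamma_i>\gamma_j'$, sum the first bound over the scales below $L$ and put $M_{ji}=0$. If $\gamma_i\le\gamma_j'$, sum it over the scales above $L$ and put $M_{ji}=\lim(D_L)_{ji}$. By the second bound, this limit is zero when $\gamma_i<\gamma_j'$. In every case
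$$|(D_L-M)_{ji}|\le C(x)L^{\gamma_i-\gamma_j'-\theta+4\zeta}.$$

Thus for a.e. $x$ there is a matrix $M(x)$, with $M_{ji}(x)=0$ unless $\gamma_i=\gamma_j'$, such that
$$|\varphi(x+v)-\varphi(x)-M(x)v|_L\le L^{5\zeta}\quad\text{for most }v\in Q_L.$$
These properties determine $M(x)$ uniquely and measurably. The function $\varphi(x+n\alpha)-\varphi(x)$ takes countably many values, so the density theorem gives $M(x+n\alpha)=M(x)$ a.e. Hence $M$ is constant.

For $v\in Q_L$, the boxes $x+Q_L$ and $x+v+Q_L$ overlap in a proportion at least $2^{-k}$. Comparing $x$ and $x+v$ with a common good point gives, on large sets and for large $L$,
$$|\varphi(x+v)-\varphi(x)-Mv|_L\le2L^{5\zeta}\qquad(v\in Q_L).\tag{5.3}$$

Substitute this into (5.2), with $L\asymp1+t$. Since $|b_j|\le CL^{1+\gamma_j'+\eta}$, we get $\operatorname{osc}(b\,Mv-\kappa(av))\le CL^{6\zeta}$ for most $v\in Q_L$, and hence for all of them. Take $v=L^{-1-\gamma_i+\theta}\mathbf e_i$, where $\mathbf e_i$ is a basis vector. On large sets this gives
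$$\operatorname{osc}\Big(\sum_jM_{ji}\,b_j(\Phi z,\tau(z,t))\,\mathbf e_j-a_i(z,t)\,\kappa\mathbf e_i\Big)\le C(1+t)^{1+\gamma_i-\theta/2}.\tag{5.4}$$

### 5.4 The derivative is a weighted permutation

Since $\kappa\mathbf e_i\not\equiv0$, Lemma 2.3(a) and (5.4) show that no column of $M$ vanishes.

Suppose that row $j$ has two nonzero entries $M_{ji},M_{ji'}$, and let $\gamma$ be the common exponent. Let $q$ be a large denominator of $\beta_j$. Put $t=c_1q$, with $c_1$ so small that $N(w_j,2t)\le q$ for all $w$, and put $c_2=c_1/(4\bar g_j)$. Fix a small $\lambda>0$. Let $W$ be the set of $w\in Y$, with $y=\pi w$, such that:

- $\|y_j+n\beta_j\|<\lambda/q$ for some $0\le n<c_2q$;
- $N(w_j,t/2)>c_2q$;
- $\sup_{0\le s\le2t}|b_{j'}(w,s)|\le(2t/\sqrt\lambda)^{1+\gamma'_{j'}}$ for all $j'\ne j$.

Any $q$ consecutive iterates of $\beta_j$ are $1/(2q)$-separated, so the first event has measure at least $c\lambda$. The second has measure $1-o(1)$ as $q\to\infty$. The third is independent of both and has measure at least $\frac12$, by Lemma 2.2. So $\nu(W)\ge c\lambda$ for large $q$, with $c$ independent of $\lambda$.

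Let $w\in W$ and $t/2\le s\le2t$. One term of $b_j(w,s)$ has size at least $c(q/\lambda)^{1+\gamma}$, and the others add up to $O(q^{1+\gamma})$. Now (5.4) holds on arbitrarily large sets, so
$$|a_i(z,t)|\ge c(t/\lambda)^{1+\gamma}\quad\text{and}\quad|a_{i'}(z,t)|\ge c(t/\lambda)^{1+\gamma}$$
on $\Phi^{-1}W$, outside a set of measure $o(1)$. These two events are independent. By Lemma 2.2, their intersection has measure at most $C\lambda^2+o(1)$. Since $\mu(\Phi^{-1}W)\ge\nu(W)/2$, this is impossible for small $\lambda$.

So every row has at most one nonzero entry. As $k=l$, after renumbering we have $M=\operatorname{diag}(M_i)$ with $M_i\ne0$, and $\gamma_i'=\gamma_i$.

By (5.4) and Lemma 2.3(a), $\kappa\mathbf e_i\equiv\kappa_i\mathbf e_i$ for some number $\kappa_i$. Since $\kappa\mathbf 1\equiv0$, all the $\kappa_i$ are equal. Now (B) follows from (5.4) and (3.3).

For (A), apply (5.3) with $L$ maximal such that $|v|\le L^{-1-\gamma_i+\theta}$. The resulting exponent is $(1+\gamma_i-5\zeta)/(1+\gamma_i-\theta)\ge1+\theta/3$. ∎

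## 6 Proofs of Proposition 3.1 and Lemma 4.1

### 6.1 Proof of Proposition 3.1

Choose $Y_0$ so that the heights are bounded and Lemmas 2.1 and 2.3 are uniform on it. In each coordinate, $e(t')-e(t)$ is a multiple of $\beta_j$ by an integer of size $O(1+|t-t'|)$. So (2.2) gives the following for $L\ge L_*$, if $L_*$ is large.

**(∗)** If $|t-t'|\le L$ and $\rho(e(t)),\rho(e(t'))\le2L^{-1+5\zeta}$, then $e(t)=e(t')$, and the two orbits cross each roof equally often between these times.

For large $R$ put
$$A_R=\{t\in\mathcal G:\ R^{-1+5\zeta}<\rho(e(t))\le(R/2)^{-1+5\zeta}\}.$$
Let $t,t+s\in A_R$ with $0\le s\le R$, and put $y=\pi S_tw$ and $e=e(t)$. By (∗), for $m=N(S_tw,s)$,
$$G^{(m)}(y)=s\mathbf 1+O(1),\qquad G^{(m)}(y+e)=(h(t+s)-h(t))\mathbf 1+O(1).$$
Since $e_j^2R^{2+\gamma_j'+\eta}=O(1)$, Taylor's formula gives $\operatorname{osc}(b(S_tw,s)e)\le C$.

On the other hand, $|e|_R>R^{5\zeta}$. So no pair $(s,s')\in[0,R]^2$ with $t+s,t+s'\in A_R$ is $R$-regular for $S_tw$. By Lemma 2.3(b), $A_R$ has density at most $R^{-\eta/2}$ in at least one of the windows $[t,t+R^{1-\zeta}]$ and $[t,t+R]$.

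Treat the two window lengths separately. Cut the line into intervals of the given length. In each interval, use the windows of points of that type tending to their infimum. This gives
$$|A_R\cap[0,L]|\le4LR^{-\eta/2}\qquad(R\le L).$$

If $\rho_0$ is small, only large $R$ occur, and the sum over $R\le L$ is less than $L/2$. So for every finite $L\in[L_0,L_1]$ there is $t_L\in[0,L]$ with $\rho(e(t_L))\le L^{-1+5\zeta}$. By (∗), $e(t_L)=e(t_{2L})$, and we take $t_0=t_{L_0}$. If $\rho(e(0))\le1/L_0$, then (∗) also gives $e(0)=e(t_{L_0})$. ∎

### 6.2 Proof of Lemma 4.1

Let $\mu(K_0)>1-\epsilon$ and $c_0=\min_i\inf f_i$. By Fubini's theorem, choose a generic $r\in(0,c_0)^k$ whose slice $\{x:(x,r)\in K_0\}$ has measure $1-O(\epsilon)$.

Let $E_1$ be a subset of this slice, of measure $1-O(\epsilon)$, on which Lemma 2.3(a) is uniform for the points $(x,r)$. We also require that their orbits spend a proportion at least $1-2\epsilon$ of $[0,L]$ in $K_0$, for all large $L$. Let $E\subset E_1$, of measure $1-O(\epsilon)$, consist of points $x$ such that $E_1$ has density at least $1-\epsilon$ in all sufficiently small boxes $x+V$, uniformly in $x$.

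Put $t_0=f_1^{(p_1)}(x_1)=O(L^{1-\zeta})$, and set
$$z=(x+v,r),\qquad z'=(x+p\alpha+v',r),\qquad t'=t-t_0.$$
Take $v,v'$ uniform in $V$. Averaging over $t\in[L/4,L/2]$, we find a time $t$ with three properties:

- $T_t(x,r)\in K_0$;
- $a_i:=a_i((x,r),t)$ satisfies $|a_i|\ge L^{1+\gamma_i-\zeta/2}$ for all $i$;
- the events $\{z,T_tz\in K_0\}$ and $\{z',T_{t'}z'\in K_0\}$ fail with total probability $O(\epsilon)$.

It suffices to show that the laws of $N(z,t)$ and $p+N(z',t')$ have common mass bounded below independently of $\epsilon$. Their first coordinates agree, by the choice of $t_0$. The other coordinates are independent, so fix $i\ge2$ and drop it from the notation.

Put $n^0=N((x,r),t)$ and $H=\delta|a|$. By (4.1) and Lemma 2.1,
$$L^{\zeta/2}\big(1+|f^{(p)}(x)-t_0|\big)\le H\le L^\gamma.$$
For an integer $n$ with $|n-n^0|\le H/(10\bar f)$, consider on $[-\delta,\delta]$ the two functions
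$$v\mapsto r+t-f^{(n)}(x+v),\qquad v\mapsto r+t'-f^{(n-p)}(x+p\alpha+v).$$

By Lemma 2.1 at $x+n^0\alpha$, both have size at most $H/4$ at $v=0$. By Lemma 2.1 at $x$ and at $x+n^0\alpha$, both derivatives equal
$$-a+O\big(\delta L^{2+\gamma+\eta}+H^{1+\gamma+\eta}+L^{(1-\zeta)(1+\gamma+\eta)}\big)=-a(1+o(1)).$$
So each function sweeps through $[0,c_0)$, and takes values there with probability at least $c_0/(4H)$. When it does, the corresponding coordinate of $N(z,t)$, respectively of $p+N(z',t')$, equals $n$.

Summing over $n$, the two laws have common mass at least $c_0/(40\bar f)$ in this coordinate. For small $\epsilon$, some vector $n$ is therefore attained both by a good $v$ and by a good $v'$. ∎

## 7 Proof of Theorem 1.3

Let $q=q_n$ and $Q=q_{n+1}\ge q^{250/(1-\Gamma)}$. All limits are taken along such $n$. The vector $qx\in\mathbb T^2$ changes by at most $1/Q$ at each roof crossing. We first match orbits on which these slow variables are close, and then bring them close by one long shift.

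**Step 1: short blocks.** Put $P_i=f_i^{(q)}(x_i)$. Let $Z$ be the set of $z$ such that
$$\|qx_i\|\ge1/q,\qquad P_i\le q^2\quad(i=1,2),\qquad\|jP_1/P_2\|\ge q^{-20}\quad(1\le j\le q^3).$$

Then $\mu(Z)\to1$. This is clear for the first two conditions. For fixed $x_2$ and $j$, the third excludes values of $P_1$ within $q^{-18}$ of one of $O(q^4)$ numbers. We have $f_1''^{(q)}\ge1$ on each of the $q$ intervals of continuity, so each such number excludes a set of $x_1$ of measure $O(q\cdot q^{-9})$. The total is $O(1/q)$.

Let $z\in Z$, and let $z'$ satisfy $\|q(x_i'-x_i)\|\le q^{-30}$ for $i=1,2$. Choose $1\le n_i\le q$ such that $x_i'+(n_i+jq)\alpha$ is within $q^{-30}$ of $x_i$ for all $|j|\le q^{25}$.

The first $q^{25}$ forward and backward iterates of all these points stay at distance at least $1/(2q^2)$ from $0$, where $f_i=O(q^2)$ and $f_i'=O(q^4)$. So their ergodic sums of length $O(q^{24})$ differ from those of $x_i$ by $o(1)$. In particular, for $|j|\le q^{22}$, the orbit of $z_i'$ reaches height $r_i$ over $x_i'+(n_i+jq)\alpha$ at time $s_i+jP_i+o(1)$, where $0\le s_i\le Cq^3$.

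By the definition of $Z$, the number $P_1/P_2$ has a denominator in $(q^3,q^{20}]$. So there are $0\le j_1\le q^{20}$ and $|j_2|\le q^{22}$ with
$$|s_1+j_1P_1-s_2-j_2P_2|\le2/q.$$
Put $s=s_1+j_1P_1\in[0,q^{23}]$. Then, for $0\le t\le q^{24}$, the point $T_{t+s}z'$ is $o(1)$-close to $T_tz$, unless $T_tz$ is $o(1)$-close to a floor or a roof.

**Step 2: the long shift.** Put $R=Qq^{64}$ and take $z,z'$ independent. With probability tending to $1$, the iterates of $x_i,x_i'$ of order $O(R)$ avoid the $1/(Rq)$-neighbourhood of $0$.

We may then replace $f_i$ by zero on this neighbourhood. The truncated function has variation $O(J)$, where $J=Q^\Gamma q^{65}$. By the Denjoy–Koksma inequality, any $Q$ consecutive terms add up to $Q\bar f_i+O(J)$.

Choose $1\le n_i\le Q$ with $\|x_i'+n_i\alpha-x_i\|\le2/Q$. Let $\sigma_i=O(Q)$ be the time at which $z_i'$ makes its $n_i$-th crossing. Since $\bar f_1/\bar f_2\in\mathscr D_1$, there are integers $j_1\ge0$ and $j_2$, both $O(q^{62})$, with
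$$s^*:=\sigma_1+j_1Q\bar f_1=\sigma_2+j_2Q\bar f_2+O(Qq^{-31}).$$
Note that $s^*=o(R)$.

The point $x_i''=x_i'+(n_i+j_iQ)\alpha$ is within $O(q^{62}/Q)$ of $x_i$. The orbit of $z_i'$ passes through $(x_i'',0)$ at time $s^*+O(Qq^{-31}+Jq^{62})$.

The first $O(R)$ iterates of the short interval between $x_i$ and $x_i''$ cover each point $O(q^{126})$ times. So the ergodic sums of length $O(R)$ at $x_i$ and $x_i''$ differ by $O(Jq^{126})$. By the assumption on $Q$, we have $Jq^{126}\le Qq^{-31}$. Since the roofs are bounded below,
$$N(z_i',t+s^*)-n_i-j_iQ=N(z_i,t)+O(Qq^{-31})\qquad(0\le t\le R).$$
Consequently, in each coordinate,
$$\|q(\pi T_{t+s^*}z'-\pi T_tz)\|\le q^{-30}\qquad(0\le t\le R).$$

**Step 3: the matching.** Cut $[0,R]$ into blocks of length $q^{24}$. With probability tending to $1$, a proportion $1-o(1)$ of them start at a time when $T_tz\in Z$. On each such block let $h(t)=t+s^*+s$, with $s$ given by Step 1.

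Remove the last $q^{23}$ time units of each block, so that $h$ is increasing. Remove also the times with $h(t)>R$. If $\mathcal P$ is a finite partition with null boundaries, then with probability tending to $1$ this map matches $\mathcal P$-names outside a proportion $o(1)$ of $[0,R]$. The product is ergodic and has zero entropy, so (F2) applies. ∎

## 8 Appendix

### 8.1 Proof of Lemma 2.1

By the Borel–Cantelli lemma, $\|x+j\alpha\|\ge c(x)(1+|j|)^{-1-\xi}$ for a.e. $x$ and all $j$. By (2.2), the points $x+j\alpha$, $|j|\le L$, are $cL^{-1-\xi}$-separated. So
$$\sum_{|j|\le L}\|x+v+j\alpha\|^{-s}\le CL^{(1+\xi)s}\qquad(s>1),$$
which gives the upper bounds for $f'$ and $f''$.

For $f$, replace it by zero on $\{\|x\|<cL^{-1-\xi}\}$. The resulting function has variation $O(L^{\gamma+\xi})$, and its mean changes by $O(L^{\gamma-1})$. Write $|n|$ as a sum of $O(L^\xi)$ denominators and apply the Denjoy–Koksma inequality to each block.

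Finally, let $q_s\le n<q_{s+1}$. Then $q_s\ge cn^{1-\xi}$, and one of the first $n$ iterates lies within $2/q_s$ of $0$. Since $f''$ is bounded below, $f''^{(n)}\ge cq_s^{2+\gamma}-Cn$. ∎

### 8.2 Proof of Lemma 2.2

Discard the points having an iterate of order at most $n$ within $\lambda/n$ of $0$. They have measure $O(\lambda)$. The integral of the sum over the remaining set is at most
$$Cn(\lambda/n)^{-\gamma}=C\lambda(n/\lambda)^{1+\gamma}.$$
Markov's inequality gives the first bound.

For the second, $|a(z,s)|$ is at most $|f'(x)|$ plus the sum of $|f'|$ over the points where the orbit crosses the floor during $(0,t]$. The expected number of crossings in a set $B$ is $t\operatorname{Leb}(B)/\bar f$, so the same argument applies. ∎

### 8.3 Proof of Lemma 2.3

We write $\gamma_j$ for $\gamma_j'$ and put $\ell=L^{1-\zeta}$. Choose $y\in\mathbb T^l$, $t\in[0,\ell]$ and $t'\in[0,L]$ uniformly. Say that an event is *typical* if it fails with probability $O(L^{-2\eta})$. Put
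$$n_j=\lfloor t/\bar g_j\rfloor,\qquad n_j'=\lfloor t'/\bar g_j\rfloor,\qquad B_j=g_j'^{(n_j)}(y_j),\qquad B_j'=g_j'^{(n_j')}(y_j).$$

Typically $t\ge\ell L^{-2\eta}$ and $t'\ge L^{1-2\eta}$. Then, by Lemma 2.1, $B_j$ increases in $y_j$ with slope at least $c\ell^{2+\gamma_j}L^{-7\eta}$ on each of $O(\ell)$ intervals. The same holds for $B_j'$ with $L$ in place of $\ell$. Together with Lemma 2.2, this shows that typically
$$|B_j|\ge\ell^{1+\gamma_j}L^{-9\eta},\qquad|B_j'|\ge L^{1+\gamma_j-9\eta},\qquad|B_j|,|B_j'|\le CL^{1+\gamma_j+4\eta}.$$

Consider two coordinates, say $1$ and $2$. Fix typical $t,t',y_2$, so that $|B_2'/B_2|\le L^{2\zeta}$. Restrict $y_1$ to the typical set where its first $n_1$ iterates stay at distance at least $\ell^{-1}L^{-2\eta}$ from $0$. There, by separation of the iterates, $|g_1''^{(n_1)}|\le C\ell^{2+\gamma_1}L^{6\eta}$.

Hence, on each of $O(L)$ intervals, the function $y_1\mapsto B_1'-(B_2'/B_2)B_1$ has derivative at least
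$$cL^{2+\gamma_1-7\eta}-CL^{2+\gamma_1-\gamma_1\zeta+6\eta}\ge c'L^{2+\gamma_1-7\eta}.$$
So its absolute value is typically at least $L^{1+\gamma_1-9\eta}$. Multiplying by $|B_2|$, we find that typically
$$|B_1'B_2-B_1B_2'|\ge L^{2+\gamma_1+\gamma_2-2\zeta}.$$

By Lemma 2.2, it is also typical that the sum of $|g_j'|$ over the iterates with index within $L^{\gamma_j+2\eta}$ of $n_j$ or $n_j'$ is at most $L^{1+\gamma_j-\theta}$.

Now apply Markov's inequality and the Borel–Cantelli lemma over the dyadic scales. For a.e. $y$ and large $L$, all these estimates hold, for every pair of coordinates, outside a proportion $L^{-\eta}$ of the pairs $(t,t')$.

Let $w$ lie over $y$. By Lemma 2.1, for large $L$ the integers $N(w_j,t)$ and $N(w_j,t')$ are within $L^{\gamma_j+2\eta}$ of $n_j$ and $n_j'$. So $b_j(w,t)$ and $b_j(w,t')$ differ from $B_j$ and $B_j'$ by at most $L^{1+\gamma_j-\theta}$. The lower bound on $|B_j'|$ gives (a).

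Finally, divide the $j$-th column of
$$\begin{pmatrix}b_1(w,t)&-b_2(w,t)\\ b_1(w,t')&-b_2(w,t')\end{pmatrix}$$
by $L^{1+\gamma_j}$. The resulting matrix has entries $O(L^{4\eta})$ and determinant at least $\frac12L^{-2\zeta}$ in absolute value. Its inverse has norm $O(L^{3\zeta})$. Doing this for every pair of coordinates proves (b). ∎
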